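\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Abb}{\mathbb{A}}
\renewcommand{\Bbb}{\mathbb{B}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}

\title{The Liouville property for automaton groups\\ of linear and quadratic activity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on a group generated by an automaton of linear activity, every symmetric probability measure with a finite moment of some order greater than one has the Liouville property, and we bound the entropy of its convolutions. This does not extend to quadratic activity: on the quadratic mother group over an alphabet of size at least three, no symmetric generating measure with finite first moment is Liouville. This settles a conjecture of Amir, Angel and Vir\'ag, positively in degree one and negatively in degree two. For groups of automorphisms of bounded type of a rooted tree we show that a finite first moment is enough, and that no smaller moment is.
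\end{abstract}

\section{Introduction}

Sidki \cite{Si00} classified finite automata by their \emph{activity}, which is either exponential or polynomial of some degree $d$. Random walks have been a central tool in the study of the groups generated by polynomial automata. Bartholdi and Vir\'ag \cite{BV05} used them to prove that the Basilica group is amenable, and Kaimanovich \cite{Kai05} turned their argument into a general method. Amenability was then established in degree $0$ (bounded activity) by Bartholdi, Kaimanovich and Nekrashevych \cite{BKN10}, and in degree $1$ (linear activity) by Amir, Angel and Vir\'ag \cite{AAV13}. Both proofs embed the group in a \emph{mother group} $M_{d,m}$, where $m$ is the size of an alphabet, and exhibit one special measure on $M_{d,m}$ with the \emph{Liouville property}.

This says nothing about other measures, or about measures on subgroups. Two conjectures were made in \cite{AAV13}. The first is that $M_{d,m}$ carries a symmetric Liouville measure with finite generating support if and only if $d\le2$. The second is that on an automaton group of degree at most $2$, \emph{every} symmetric, finitely supported measure is Liouville. Amir and Vir\'ag \cite{AV14} proved that the mother groups of degree $d\ge 3$ are not Liouville, leaving open the case $(d,m)=(3,2)$. Amir, Angel, Matte Bon and Vir\'ag \cite{AAMV16} proved the second conjecture in degree $0$, and more generally for all groups of automorphisms of \emph{bounded type}. They raised the question of treating degrees $1$ and $2$.

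There have been two main advances since. Using a criterion of Juschenko, Nekrashevych and de la Salle \cite{JNS16}, it was shown in \cite{AAV25} that quadratic automaton groups are amenable, because the Schreier graph of the zero ray of $M_{2,m}$ is recurrent. The Liouville property in degrees $1$ and $2$ is left open there. Matte Bon, Nekrashevych and Zheng \cite{MNZ25} proved the Liouville property for \emph{contracting} groups whose limit space has conformal dimension less than $2$. Their theorem covers contracting groups of polynomial activity and symmetric measures with a finite moment of order greater than $1$. It does not apply to the mother groups of positive degree, which are not contracting, nor to the basic linear example, the long-range group of \cite{AAV13}.

\subsection{Statement of results}

Our first result proves the second conjecture in degree $1$.

\begin{mainthm}\label{T:linear}
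Let $G$ be generated by a finite automaton of bounded or linear activity, and let $\mu$ be a symmetric probability measure on $G$ with a finite moment of some order $r>1$. Then $\mu$ has the Liouville property. Moreover
\[
H(\mu^{*t})\le \frac{Ct}{(\log t)^{\beta}}\qquad(t\ge2),
\]
where $\beta>0$ depends only on $G$ and $r$. If $G\le M_{1,m}$ and $r=2$, one can take $\beta=1-\alpha$ with $\alpha=\log m/\log\frac{m^2}{m-1}$.
\end{mainthm}

The support of $\mu$ need not generate $G$. The number $\alpha$ is the exponent in the bound $H(\mu^{*t})\le Ct^\alpha$ obtained in \cite{BKN10,AAMV16} for bounded activity.

The second result shows that both conjectures are false in degree $2$. The literature contains two versions $N_{d,m}\le M_{d,m}$ of the mother group (see Section~\ref{S:mother}), and we treat both.

\begin{mainthm}\label{T:quadratic}
Let $d,m\ge2$ with $(d,m)\ne(2,2)$. Let $\mu$ be a symmetric probability measure on $M_{d,m}$ with finite first moment, whose support generates a group containing $N_{d,m}$. Then $\mu$ does not have the Liouville property.
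\end{mainthm}

For finitely supported measures, the new cases are $d=2$, $m\ge3$ and $(d,m)=(3,2)$. In particular, simple random walk on $M_{2,3}$ has positive speed, although the Schreier graph of the zero ray is recurrent.

\begin{coro}
The statement ``every symmetric, finitely supported measure on every automaton group of degree $d$ is Liouville'' holds if and only if $d\le1$.
\end{coro}

Finally, the main theorem of \cite{AAMV16} concerns automorphisms that need not be finite-state. We extend it from finitely supported measures to the optimal moment.

\begin{mainthm}\label{T:bounded}
Let $G$ be a finitely generated group of automorphisms of bounded type of a spherically homogeneous rooted tree with bounded valencies. Then every symmetric probability measure on $G$ with finite first moment has the Liouville property.
\end{mainthm}

Theorems \ref{T:linear} and \ref{T:bounded} both fail for moments of any order less than $1$ (Proposition~\ref{P:sharp}). Two borderline cases remain open: the group $M_{2,2}$, and the value $r=1$ in Theorem~\ref{T:linear}.

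\subsection{Preliminaries on the Liouville property}

Let $\mu$ be a probability measure on a countable group. It has the \emph{Liouville property} if every bounded function $F$ on $\langle\supp\mu\rangle$ satisfying $F(g)=\sum_h F(gh)\mu(h)$ is constant. Moments of $\mu$ are taken with respect to a word metric. A measure with finite first moment has finite entropy $H(\mu)$. For measures of finite entropy, the Liouville property is equivalent to $H(\mu^{*t})=o(t)$, by \cite{KV83,De80}.

We bound entropy by encoding group elements. A random string of mean length $\ell$ over a finite alphabet has entropy at most $C(\ell+1)$, where $C$ depends only on the size of the alphabet. The same bound holds for any function of the string.

\subsection{Structure of the paper and overview of the proofs}

Section~\ref{S:trees} fixes notation. Section~\ref{S:tools} contains two general lemmas, one for proving the Liouville property and one for disproving it.

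Theorem~\ref{T:linear} is proved in Section~\ref{S:linear}. In \cite{AAMV16} the length of a section is bounded by the number of traverses between two sets in a finite Schreier graph, and traverses become rare at deep levels. In linear activity they do not, and we use two levels $n$ and $n+l$ instead. At level $n$ we cut each section into few segments, each of which is described by elements of the bounded activity mother group. (A reduction to bounded activity also underlies \cite{AAV13}.) We then count traverses inside the segments, $l$ levels further down. The main point is that the rate of these traverses is exponentially small in $l$, \emph{uniformly in $n$}.

Theorem~\ref{T:quadratic} is proved in Section~\ref{S:quadratic}. The mother group acts on ``two-scale'' rays, made of two rays separated by an infinitely long block of zeros. We show that the Schreier graph of this action is transient already in degree $2$. As a result, the germ of the germ of the random walk stabilizes modulo a subgroup.

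Section~\ref{S:bounded} contains the proof of Theorem~\ref{T:bounded} and the example showing that its moment condition is sharp.

\section{Rooted trees and mother groups}\label{S:trees}

\subsection{Sections and activity}

We follow the conventions of \cite{AAMV16}. Given a bounded sequence $(m_i)$, the vertices of level $n$ of the spherically homogeneous tree are the words $v=x_n\dots x_1$ with \emph{digits} $x_i\in\{0,\dots,m_i-1\}$. We call $x_1$ the \emph{first} digit and $x_n$ the \emph{last}, and say that $x_{i+1}$ \emph{follows} $x_i$. Rays are left-infinite words. We write $v^{(j)}$ for the word formed by the first $j$ digits of $v$. The \emph{weight} $\|v\|$ is the number of non-zero digits.

Automorphisms act on the right. The \emph{section} $g|_v$ is defined by $(wv)\cdot g=(w\cdot g|_v)(v\cdot g)$, and satisfies
\begin{equation}\label{E:cocycle}
(gh)|_v=g|_v\,h|_{v\cdot g}.
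\end{equation}
An automorphism is determined by its action on a level together with its sections at that level.

Except in Section~\ref{S:bounded}, the tree is regular, with digits in $X=\{0,\dots,m-1\}$, and $X_*=X\setminus\{0\}$. We write $g=(g|_0,\dots,g|_{m-1})\rho$, where $\rho\in S_m$ is the action on the first level. The group $S_m$ is identified with the automorphisms that only permute the first digit. A \emph{finite automaton} is a finite set of automorphisms closed under taking sections. Its \emph{degree} is the least $d\ge0$ such that its elements have $O(n^d)$ non-trivial sections at level $n$.

\subsection{The mother groups}\label{S:mother}

For a group $B$ of automorphisms, let $D(B)\cong B\wr S_{m-1}$ be the group of all automorphisms of the form
\[
h=(h,b_1,\dots,b_{m-1})\rho,\qquad b_x\in B,\quad 0\cdot\rho=0 .
\]
Put $A_{-1}=M_{-1}=S_m$, and for $k\ge0$ put
\[
A_k=D(A_{k-1}),\qquad D_k=D(M_{k-1}),\qquad M_k=\langle S_m,D_k\rangle .
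\]
The groups $A_k$ are finite. By induction $D_d=\langle A_0,\dots,A_d\rangle$ and $M_d=\langle A_{-1},\dots,A_d\rangle$. The group $M_d=M_{d,m}$ is the mother group of degree $d$ of \cite{AAV13}, with a larger generating set.

\begin{thm}[{\cite[Section 5]{AAV13}}]\label{T:embed}
Every group generated by a finite automaton of degree $d$ is isomorphic to a subgroup of $M_{d,m}$ for some $m$.
\end{thm}

For $k\ge0$, an element of $A_k$ replaces each of the first $k+1$ non-zero digits of a word by a non-zero digit, permutes the digit that follows the $(k+1)$st non-zero digit, and changes nothing else. The permutations it uses depend only on the values of the non-zero digits read earlier.

For $\sigma\in S_m$, let $a_{k,\sigma}\in A_k$ be the element that only applies $\sigma$ to the digit following the $(k+1)$st non-zero digit, and let $a_{-1,\sigma}=\sigma$. The elements $a_{k,\sigma}$ with $-1\le k\le d$ form an automaton of degree $d$. They generate the group $N_d=N_{d,m}$, which is called the mother group in \cite{AAV25}.

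A \emph{letter of type $k$} is an element of $A_k$, labelled by $k$. For $n\ge1$, a vertex $v\in X^n$ is \emph{active} for such a letter $s$ if
\begin{equation}\label{E:active}
\|v\|\le k,\qquad\text{or}\qquad \|v\|=k+1\text{ and the last digit of $v$ is non-zero.}
\end{equation}
In this case $v\cdot s$ has its zeros in the same positions as $v$, and $s|_v\in A_{k-\|v\|}$. We then regard $s|_v$ as a letter of type $k-\|v\|$. If $v$ is not active, $s|_v$ is trivial and we regard it as the empty word.

\section{Tools for random walks}\label{S:tools}

\subsection{Counting crossings}

Consider a finite set of letters with an involution $s\mapsto s^{-1}$. Suppose that the letters act by permutations on a countable set $V$, with inverse letters acting by inverse permutations. The \emph{trajectory} of $v\in V$ under a word $\bw=s_1\dots s_L$ is the sequence $v_i=v\cdot s_1\cdots s_i$.

Let $f:V\to[0,1]$ be equal to $1$ outside a finite set. A \emph{crossing} of $f$ by the trajectory is a time interval $[a,b]$ with $\{f(v_a),f(v_b)\}=\{0,1\}$. For each $v$, take the maximal number of crossings with disjoint interiors, and let $N_f(\bw)$ be the sum of these numbers over $v\in V$. Also put
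\[
\Delta_f(\bw,v)=\sum_{i=1}^L|f(v_i)-f(v_{i-1})|,\qquad
\En(f)=\max_s\sum_{v\in V}|f(v\cdot s)-f(v)|^r ,
\]
where $r\in[1,2]$ is fixed.

Let $\bu_1,\bu_2,\dots$ be i.i.d.\ random words whose law is invariant under formal inversion, and let $\bw_t=\bu_1\cdots\bu_t$. Every symmetric measure $\mu$ on the group generated by the letters has a \emph{lift} of this kind: sample $g$ from $\mu$, write it as a shortest word, and invert that word with probability $1/2$. The word $\bw_t$ then represents an element of law $\mu^{*t}$.

The next lemma is a form of the traverse count of \cite{AAMV16}. The use of $\ell^r$ energies and the separate treatment of long jumps come from \cite{MNZ25}.

\begin{lemma}\label{L:cross}
We have
\[
\E N_f(\bw_t)\le30\,t\ \E\sum_{v\in V}\min\{\Delta_f(\bu_1,v),\Delta_f(\bu_1,v)^2\}\le 30\,t\ \En(f)\ \E|\bu_1|^r .
\]
\end{lemma}

\begin{proof}
The second inequality holds because $\min\{\Delta,\Delta^2\}\le\Delta^r$, and because H\"older's inequality gives $\sum_v\Delta_f(\bu,v)^r\le|\bu|^r\En(f)$.

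For the first, let $J$ be the expectation in the middle term. Fix $v$ and a family of crossings with disjoint interiors. Put $Y_i=v\cdot\bw_i$ and $\Delta_i=\Delta_f(\bu_i,Y_{i-1})$. Call step $i$ \emph{rough} if $\Delta_i\ge1/3$. At most $\Delta_i+2$ of the crossings have their first or last letter in $\bu_i$, and for a rough step $\Delta_i+2\le21\min\{\Delta_i,\Delta_i^2\}$. The map $v\mapsto v\cdot\bw_{i-1}$ is a bijection independent of $\bu_i$. So, summing over $v$, the expected number of crossings that begin or end in a rough step is at most $21tJ$.

Any other crossing begins in a step $i$ and ends in a step $j>i$, neither of them rough. Then one of $Y_i,Y_{j-1}$ lies in $P=\{f<1/3\}$ and the other in $Q=\{f>2/3\}$. Hence there is a time $\tau\in[i,j-2]$ such that $Y_\tau$ lies in one of these two sets and the next visit of $(Y_i)$ to $P\cup Q$ is to the other. Different crossings give different times $\tau$.

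The Markov chain $(Y_i)$ has symmetric transition probabilities. For fixed $\tau$, the probability of the event just described, summed over $v$, is therefore twice the effective conductance between $P$ and $Q$. Apply Dirichlet's principle \cite[Chapter 2]{LP16} to the function $3f-1$ truncated to $[0,1]$. It shows that twice this conductance is at most
\[
9\,\E\sum_v\big(f(v\cdot\bu_1)-f(v)\big)^2\le9J .
\]
Summing over $\tau\le t$ completes the proof.
\end{proof}

\subsection{Stabilization of a cocycle}

The following is the classical lamplighter argument of \cite{KV83}, in the form used for germs by Erschler \cite{Er04}.

\begin{lemma}\label{L:lamp}
Let $\mu$ be a symmetric measure whose support generates $G$, and let $G$ act transitively on a set $O$. Let $L_0\le L$ be groups, and let $c:G\times O\to L$ satisfy $c(gh,y)=c(g,y)c(h,y\cdot g)$. Suppose that
\begin{enumerate}
\item[(i)] the Markov chain induced by $\mu$ on $O$ is transient;
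\item[(ii)] $\sum_{y\in O}\mu\{g:c(g,y)\notin L_0\}<\infty$;
\item[(iii)] every $y\in O$ is fixed by some $a\in G$ with $c(a,y)\notin L_0$.
\end{enumerate}
Then $\mu$ does not have the Liouville property.
\end{lemma}

\begin{proof}
Let $(\bg_t)$ be the random walk. Say that a \emph{change} occurs for $y$ at time $t$ if $c(\bg_t^{-1}\bg_{t+1},y\cdot\bg_t)\notin L_0$. The Green function $\mathcal G$ of the induced chain satisfies $\mathcal G(y,z)=\mathcal G(z,y)\le\mathcal G(y,y)<\infty$. By (ii), the expected number of changes is finite. The Markov property at a large time then gives a point $y$ for which, with probability greater than $1/2$, no change ever occurs.

The function $F(g)=\P\big(c(g\bg_t,y)\in L_0\text{ for all large }t\big)$ is bounded and harmonic, and $F(e)>1/2$. For $a$ as in (iii) we have $c(a\bg_t,y)=c(a,y)c(\bg_t,y)$. Hence $F(a)\le1-F(e)<1/2$.
\end{proof}

\section{Proof of Theorem \ref{T:linear}}\label{S:linear}

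By Theorem~\ref{T:embed} we may assume that $\mu$ is a measure on $M_1=M_{1,m}$, since an embedding increases word lengths by at most a constant factor. We may also assume that $1<r\le2$. The letters in this section are those of types $-1$, $0$ and $1$. Fix $q\in(0,1)$ such that, with $\lambda=1-q$,
\[
\kappa:=\lambda^r+(m-1)q^r<1 .
\]
Every small enough $q$ will do, because $r>1$. For $r=2$ we take $q=1/m$, so that $\kappa=(m-1)/m$. Constants $C$ depend only on $m$, $r$ and $q$, and in Section~\ref{S:entropy} also on $\mu$.

\subsection{Test functions on the levels of the tree}

Define $F_n:X^n\to[0,1]$ by $F_0=0$ and
\[
F_{n+1}(0v)=\lambda F_n(v),\qquad F_{n+1}(xv)=1-qF_n(v)\quad(x\in X_*).
\]
The value $F_n(v)$ depends only on the positions of the zeros of $v$. We have $F_n(0^n)=0$ and $F_n(x0^{n-1})=1$ for $x\in X_*$. If the last digit of $v$ is non-zero, then $F_n(v)\ge\lambda$. For a letter $s$ put
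\[
e_n(s)=\sum_{v\in X^n}|F_n(v\cdot s)-F_n(v)|^r.
\]

\begin{lemma}\label{L:F}
Let $n\ge1$. If $s$ has type $-1$, then $e_n(s)\le2\kappa^{n-1}$. If $s$ has type $0$, then $e_n(s)=0$. If $s$ has type $1$, then $e_n(s)\le C$.
\end{lemma}

\begin{proof}
We have $e_1(s)\le2$ for type $-1$, and $e_1(s)=0$ for the other types. Fix $v\in X^n$ and consider the contribution of the words $xv$, $x\in X$, to $e_{n+1}(s)$.

If $s|_v$ is not a letter of type $-1$, it fixes the digit $0$, and the contribution is $\kappa|F_n(v\cdot s)-F_n(v)|^r$. If $s|_v$ is a letter of type $-1$, then $F_n(v\cdot s)=F_n(v)$. At most two terms are then non-zero, and each equals $(1-qF_n(v)-\lambda F_n(v))^r=(1-F_n(v))^r$. Thus
\[
e_{n+1}(s)\le\kappa\,e_n(s)+2\sum_{v:\ s|_v\text{ has type }-1}(1-F_n(v))^r .
\]
For $s$ of type $-1$ the sum is empty. For type $0$ it runs over the words $x0^{n-1}$ and vanishes. For type $1$ it runs over the words $v=x'0^ax0^b$ with $x,x'\in X_*$. For these $1-F_n(v)=q\lambda^a$, so the sum is bounded uniformly in $n$. The lemma follows since $\kappa<1$.
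\end{proof}

From $F_n$ we obtain two cut-off functions. For $r=2$, the second corresponds to the linear lower bound on resistances proved in \cite{AAV25}.

\begin{lemma}\label{L:cutoff}
For $n\ge2$ there are functions $\chi,\psi:X^n\to[0,1]$ with the following properties.
\begin{enumerate}
\item $\chi(u)=0$ if $\|u\|\le1$, and $\chi(u)=1$ if $\|u\|=2$ and the last digit of $u$ is non-zero. Moreover $\En(\chi)\le C$.
\item $\psi(0^n)=0$, and $\psi(u)=1$ if the last digit of $u$ is non-zero. Moreover $\En(\psi)\le Cn^{1-r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Compose $F_n$ with a Lipschitz map to $[0,1]$ that equals $0$ on $[0,\lambda^2]$ and $1$ on $[\lambda,1]$. The result has bounded energy by Lemma~\ref{L:F}. It has the required values, except at the $2(m-1)$ words $x0^{n-1}$ and $0x0^{n-2}$. Resetting it to $0$ at these words adds a bounded amount to the energy.

(2) Let $\ell(u)$ be the position of the last non-zero digit of $u$, with $\ell(0^n)=0$. Put $\Phi(0^n)=0$. For $u\ne0^n$ put
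\[
\Phi(u)=j-\frac{\log F_j(u^{(j)})}{\log\lambda},\qquad \ell(u)\le j\le n .
\]
This does not depend on $j$, and taking $j=\ell(u)$ shows that $\ell(u)-1\le\Phi(u)\le\ell(u)$.

A letter $s$ changes $\ell$ by at most one. Group the words $u$ according to $j=\max\{\ell(u),\ell(u\cdot s)\}$; within a group, $u$ is determined by $u^{(j)}$. If $j\ge2$, then $F_j\ge\lambda^2$ at both $u^{(j)}$ and $u^{(j)}\cdot s$. So this group contributes at most $Ce_j(s)\le C$ to $\sum_u|\Phi(u\cdot s)-\Phi(u)|^r$. The words with $j\le1$ contribute at most $m$. Hence $\En(\Phi)\le Cn$, and $\psi=\min\{1,\Phi/(n-1)\}$ is as required.
\end{proof}

\subsection{Two auxiliary actions}

Fix $n\ge2$ and $l\ge1$. Let $Z=X^l$, and let $Z'=\{wx:w\in X^l,\ x\in X_*\}\subset X^{l+1}$. We let the letters act on these sets as follows, writing $z*s$ for the action.
\begin{itemize}
\item On $Z$, letters of types $-1$ and $0$ act as usual, and letters of type $1$ act trivially.
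\item On $Z'$, letters of types $0$ and $1$ act as usual, and letters of type $-1$ act trivially.
\end{itemize}
The letters then act on $Z\times X^n$ and on $Z'\times X^n$ by
\[
(z,u)\cdot s=(z*s|_u,\ u\cdot s).
\]
The letter $s^{-1}|_{u\cdot s}$ is the inverse of $s|_u$ and has the same type, so inverse letters act by inverse permutations. These actions need not factor through $M_1$, and Lemma~\ref{L:cross} does not require that they do.

Let $\bar F(w)$ be the average of $F_l(w\cdot\sigma)$ over $\sigma\in S_m$. The function $\bar F$ is invariant under $A_{-1}$, and $F_l$ is invariant under $A_0$. By Lemma~\ref{L:F} and convexity,
\begin{equation}\label{E:close}
\sum_{w\in X^l}|\bar F(w)-F_l(w)|^r\le2\kappa^{l-1}.
\end{equation}
Define $f$ on $Z\times X^n$ and $f'$ on $Z'\times X^n$ by
\[
f(w,u)=(1-\chi(u))F_l(w)+\chi(u)\bar F(w),\qquad
f'(wx,u)=\begin{cases}F_l(w)&\text{if }u=0^n,\\ \bar F(w)&\text{otherwise.}\end{cases}
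\]

\begin{lemma}\label{L:ff}
We have $\En(f)\le C\kappa^l$ and $\En(f')\le C\kappa^l$, uniformly in $n$.
\end{lemma}

\begin{proof}
Fix a letter $s$. For each $u\in X^n$ we bound the contribution of the points $(z,u)$ to the energy. For $f$ there are three cases.
\begin{itemize}
\item Suppose $s|_u$ is empty or has type $1$. Then $w$ does not move. By \eqref{E:close} the contribution is at most $2\kappa^{l-1}|\chi(u\cdot s)-\chi(u)|^r$. These terms sum to at most $C\kappa^l$.
\item Suppose $s|_u$ has type $0$. Then $\|u\|=\|u\cdot s\|\le1$, so $f=F_l$ over both $u$ and $u\cdot s$. The contribution is $0$.
\item Suppose $s|_u$ has type $-1$. Then $u$ and $u\cdot s$ have non-zero last digits and the same weight, which is $1$ or $2$. For weight $2$ we have $f=\bar F$ over both, and the contribution is $0$. There are only $m-1$ such words of weight $1$. Over them $f=F_l$, and each contributes at most $2\kappa^{l-1}$.
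\end{itemize}

For $f'$, note that a letter of type $k\in\{0,1\}$ acts on $wx\in Z'$ by permuting $x$ and moving $w$ by an element of $A_{k-1}$. If neither $u$ nor $u\cdot s$ is $0^n$, then $s|_u$ does not have type $1$. So $w$ is moved by an element of $A_{-1}$, and the contribution is $0$. If $u=u\cdot s=0^n$, the contribution is at most $2(m-1)\kappa^{l-1}$ by Lemma~\ref{L:F}. At most two words $u$ remain. For them $s$ has type $-1$ and $s|_u$ is empty, and \eqref{E:close} gives the same bound.
\end{proof}

\subsection{Entropy estimate}\label{S:entropy}

\begin{prop}\label{P:code}
Fix $n\ge2$ and $l\ge1$. The element of $M_1$ represented by a word $\bw$ can be recovered from a string, over a finite alphabet depending only on $m$, of length at most
\[
C\big(m^{n+l}+m^lN_\psi(\bw)+N_f(\bw)+N_{f'}(\bw)\big).
\]
\end{prop}

\begin{proof}
Let $\bw=s_1\dots s_L$ represent $g$. The action of an automorphism on level $j$ is specified by at most $m^j$ elements of $S_m$, one for each vertex of smaller level. We record the action of $g$ on level $n$ in this way. It remains to record the sections $g|_u$ for $u\in X^n$.

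Say that $u$ \emph{reads} $s_i|_{u_{i-1}}$ at time $i$. By \eqref{E:cocycle}, $g|_u$ is the product of the letters read by $u$. Cut $\{1,\dots,L\}$ greedily into intervals, called the \emph{segments} of $u$, so that no segment contains readings of both type $1$ and type $-1$. A letter of type $1$ is read only when $u_{i-1}=0^n$, where $\psi=0$. A letter of type $-1$ is read only when the last digit of $u_{i-1}$ is non-zero, where $\psi=1$. Each cut thus yields a crossing of $\psi$, and these crossings have disjoint interiors. The total number of segments of all $u\in X^n$ is therefore at most
\begin{equation}\label{E:segments}
m^n+N_\psi(\bw).
\end{equation}
We record $g|_u$ by recording, for each segment in turn, the product $h$ of the letters read in it. There are two kinds of segments.

\emph{Segments with no reading of type $1$.} We record the action of $h$ on level $l$ and the sections $h|_w$ for $w\in Z$. During the segment, the letters read act on $Z$ as usual. Consider the trajectory $(w_i,u_i)$ in $Z\times X^n$ whose first coordinate is $w$ at the start of the segment.

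The section $h|_w$ is the product of the sections at $w_{i-1}$ of the letters read. By \eqref{E:active}, only readings of type $0$ contribute. Such a reading contributes a letter of type $0$ when $w_{i-1}=0^l$, a letter of type $-1$ when $w_{i-1}=x0^{l-1}$ with $x\in X_*$, and nothing otherwise. At a reading of type $0$ we have $\|u_{i-1}\|\le1$, so $f(w_{i-1},u_{i-1})=F_l(w_{i-1})$. This value is $0$ when a letter of type $0$ is contributed, and $1$ when a letter of type $-1$ is contributed.

Since $A_{-1}$ and $A_0$ are groups, consecutive letters of equal type can be multiplied out. This writes $h|_w$ as a word in $A_{-1}\cup A_0$ whose length is at most one more than the number of crossings of $f$ by this trajectory during the segment.

\emph{The other segments.} These have no reading of type $-1$, so $h\in D_1$. Such an element is determined by its action on level $l+1$ and its sections at the vertices $wx\in Z'$, and we record these. During the segment, the letters read act on $Z'$ as usual.

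By \eqref{E:active}, only readings of type $1$ contribute to $h|_{wx}$. Such a reading contributes a letter of type $0$ when the current value of $w$ is $0^l$, a letter of type $-1$ when it is $x'0^{l-1}$ with $x'\in X_*$, and nothing otherwise. At a reading of type $1$ we have $u_{i-1}=0^n$, so $f'$ equals $0$ and $1$ in these two cases respectively. As before, $h|_{wx}$ is a word in $A_{-1}\cup A_0$ of length at most one more than the number of crossings of $f'$ by the corresponding trajectory during the segment.

\emph{Total length.} Fix $u$ and one of its segments. The map from the first coordinate at time $0$ to the first coordinate at the start of the segment is a bijection of $Z$, and likewise of $Z'$. Crossings found in different segments of $u$ have disjoint interiors. So all the crossings used above number at most $N_f(\bw)+N_{f'}(\bw)$. Everything else, including separators and a symbol for the kind of segment, takes at most $Cm^l$ symbols per segment. The proposition follows from \eqref{E:segments}.
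\end{proof}

\begin{proof}[Proof of Theorem \ref{T:linear}]
Apply Proposition~\ref{P:code} to the random word $\bw_t$ given by a lift of $\mu$. By Lemmas \ref{L:cross}, \ref{L:cutoff} and \ref{L:ff},
\[
H(\mu^{*t})\le C\big(m^{n+l}+t\,m^ln^{1-r}+t\,\kappa^l\big).
\]
For large $t$ take $n=\lfloor\frac12\log_mt\rfloor$, and let $l$ be the least integer with $(m/\kappa)^l\ge n^{r-1}$. The first term is then $O(\sqrt t\log t)$. The other two are $O(tn^{-\beta})$, where
\[
\beta=(r-1)\frac{\log(1/\kappa)}{\log(m/\kappa)}>0 .
\]
For $r=2$ and $\kappa=(m-1)/m$ this is $1-\alpha$. In all cases $H(\mu^{*t})=o(t)$, so $\mu$ is Liouville.
\end{proof}

\section{Proof of Theorem \ref{T:quadratic}}\label{S:quadratic}

Define $\theta$ by $m^\theta=m/(m-1)$. Then $\theta=1$ for $m=2$, and $\theta<1/2$ for $m\ge3$. The hypothesis on $(d,m)$ therefore gives
\begin{equation}\label{E:theta}
\theta\le d-\tfrac32 .
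\end{equation}
In this section constants depend only on $d$ and $m$ unless indicated otherwise.

\subsection{Resistances in the finite Schreier graphs}

For $k\ge0$, let $\Lambda_{k,n}$ be the simple graph underlying the Schreier graph of $N_k$ on $X^n$. Two words are adjacent if they differ in exactly one digit, and this digit either is the first or follows one of the first $k+1$ non-zero digits. We use two kinds of subgraphs of $\Lambda_{d,n}$. Words that are too short are always padded with zeros on the left.
\begin{itemize}
\item For fixed $w$, the words $wv$ with $v\in X^j$ span a copy of $\Lambda_{d,j}$, which we call a \emph{base}. (The same holds in $\Lambda_{0,n}$, with copies of $\Lambda_{0,j}$.)
\item For fixed $u$ of weight $d$ with non-zero last digit, the words $zu$ with $z\in X^j$ span a copy of $\Lambda_{0,j}$, which we call a \emph{fibre}.
\end{itemize}

A \emph{flow} from a probability measure $\nu$ to a probability measure $\nu'$ is an antisymmetric function on edges with divergence $\nu-\nu'$. Its \emph{energy} is its squared $\ell^2$ norm. We use the following standard facts \cite[Chapter 2]{LP16}. Effective resistance is a metric. If all resistances between a point of $\supp\nu$ and a point of $\supp\nu'$ are at most $R$, then by convexity some flow from $\nu$ to $\nu'$ has energy at most $R$. Energies of edge-disjoint flows add. In particular, splitting a flow equally among $N$ disjoint copies of a graph divides its energy by $N$.

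Upper bounds on resistances in mother graphs are due to Amir and Vir\'ag \cite{AV14}. The next two lemmas are of the same kind and we claim no novelty for them. We include proofs of the forms we need.

\begin{lemma}\label{L:res0}
The graph $\Lambda_{0,k}$ is connected, and the resistance between any two of its vertices is at most $Cm^{\theta k}$.
\end{lemma}

\begin{proof}
Let $J_k$ be the least energy of a flow from $0^k$ to the uniform measure on $\{x0^{k-1}:x\in X_*\}$. Then $J_1\le1$. In $\Lambda_{0,k+1}$, run the optimal flow in the base $0X^k$. Next cross the edges from $0x0^{k-1}$ to $x'x0^{k-1}$, for $x,x'\in X_*$, in equal proportions. Finally run the optimal flow backwards, split among the $m-1$ bases $x'X^k$. This gives $J_{k+1}\le\frac m{m-1}J_k+1$, so $J_k\le Cm^{\theta k}$.

Using a single $x'$ instead gives $\Res(0^{k+1},x'0^k)\le2J_k+1$. Any word can be turned into $0^k$ by erasing its non-zero digits one at a time, starting from the first. Erasing the digit in position $j$ takes place in a copy of $\Lambda_{0,j}$ and costs resistance at most $Cm^{\theta j}$. Now sum over $j\le k$.
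\end{proof}

Let $U_b$ be the set of words of length $b$ and weight $d-1$. For $b\ge d$ we have $|U_b|\ge b^{d-1}/C$.

\begin{lemma}\label{L:resd}
The resistance in $\Lambda_{d,n}$ between any two words of weight at most $d$ is at most $C\sqrt n$.
\end{lemma}

\begin{proof}
Let $R_n=\max_{j\le n}\Res_{\Lambda_{d,j}}(0^j,10^{j-1})$. Erasing digits as above shows that a word of weight at most $d$ is within resistance $dR_n$ of $0^n$. So it suffices to prove that $R_n\le C\sqrt n$.

Fix $\varepsilon>0$ with $10d\sqrt{2\varepsilon}\le1/4$, and let $n$ be large. Put $b=\lfloor\varepsilon n\rfloor$, and let $k$ be the least integer with $m^k\ge80dn$. Let $u\in U_b$ and $w\in X^k$ be independent and uniform. For $i\ge b$ put $\hat u_i=10^{i-b}u$. This word has length $i+1$ and weight $d$, and its last digit is non-zero.

We construct a flow in $\Lambda_{d,n}$ as a sum of five flows, each described by the laws of its endpoints. Write $\delta=Cm^{\theta k}/|U_b|$. By Lemma~\ref{L:res0}, this bounds the energy of a flow split among $|U_b|$ fibres isomorphic to $\Lambda_{0,k+1}$ or $\Lambda_{0,k+2}$.
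\begin{enumerate}
\item Go from $0^n$ to $\hat u_b$ in a base $\Lambda_{d,b+1}$. The energy is at most $dR_{b+1}$.
\item Go from $\hat u_b$ to $1w\hat u_b$ in fibres. The energy is at most $\delta$.
\item For each $b\le i<n-k-2$, go from $01w\hat u_i$ to $1w0\hat u_i$ in fibres. The $i$th flow is supported on words whose $d$th non-zero digit is in position $i+1$. So these flows are disjoint, and their sum has energy at most $n\delta$.
\item For each $b\le i<n-k-2$, go from $1w0\hat u_i$ to $1w\hat u_{i+1}$ in the $m^k$ bases $1wX^{i+2}$. The $i$th flow is supported on words whose last non-zero digit is in position $i+k+3$. So these flows are disjoint too, and their sum has energy at most $n\cdot2dR_n/m^k\le R_n/40$.
\item Go from $1w\hat u_{n-k-2}$ to $10^k\hat u_{n-k-2}$ in fibres. The energy is at most $\delta$.
\end{enumerate}
The sum is a flow from $0^n$ to a measure supported on words $v$ of weight $d+1$ with non-zero last digit. Its energy is at most five times the sum of the five bounds. By \eqref{E:theta}, $n\delta\le C_\varepsilon n^{\theta+2-d}\le C_\varepsilon\sqrt n$.

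For each such $v$, the words $0v$ and $1v$ are adjacent in $\Lambda_{d,n+1}$. Run our flow in the base $0X^n$, cross these edges, and run it backwards in the base $1X^n$. The three parts are edge-disjoint and the middle one has energy at most $1$. Hence
\[
\Res_{\Lambda_{d,n+1}}(0^{n+1},10^n)\le10dR_{b+1}+\tfrac14R_n+C'_\varepsilon\sqrt n .
\]
Take $K\ge2C'_\varepsilon$ large enough to handle small $n$, and suppose that $R_j\le K\sqrt j$ for all $j\le n$. Since $b+1\le2\varepsilon n$, the right side is at most $K\sqrt n$. Thus $R_{n+1}\le K\sqrt{n+1}$, and the lemma follows by induction.
\end{proof}

\subsection{The action on two-scale rays}

Let $E$ be the set of rays of finite weight, and let $\bar0\in E$ be the zero ray. Put $Y=E\times X_*\times E$. For $y=(w,x,u)\in Y$ let $\|y\|=\|w\|+1+\|u\|$, and consider the finite words
\[
y^{i,j}=w^{(i)}\,x\,u^{(j)} .
\]
The only points with $\|y\|=1$ are the $m-1$ points $o_x=(\bar0,x,\bar0)$.

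\begin{lemma}\label{L:twoscale}
For $g\in M_d$ and $y\in Y$ there are unique $y\cdot g\in Y$ and $c(g,y)\in D_{d-1}$ such that
\[
y^{i,j}\cdot g=(y\cdot g)^{i,j}\quad\text{and}\quad g|_{y^{i,j}}=c(g,y)
\]
for all large enough $i$ and $j$. This defines an action of $M_d$ on $Y$, and $c(gh,y)=c(g,y)c(h,y\cdot g)$. If $s\in A_{-1}\cup\dots\cup A_d$ and $\|y\|>1$, then $c(s,y)\in D_{d-2}$.
\end{lemma}

\begin{proof}
Let $s\in A_k$. For large $i$ and $j$, the last digits of $w^{(i)}$ and $u^{(j)}$ are zero, and increasing $i$ or $j$ only inserts more zeros after them. By the description in Section~\ref{S:mother}, $s$ leaves the inserted zeros unchanged and is otherwise unaffected by them, and it keeps the digit $x$ non-zero. So $y\cdot s$ and $c(s,y)$ exist.

By \eqref{E:active}, $c(s,y)$ lies in $A_{k-\|y\|}$ if $\|y\|\le k$, and is trivial otherwise. Hence $c(s,y)\in D_{d-1}$, and $c(s,y)\in D_{d-2}$ if $\|y\|>1$. Existence passes to products by \eqref{E:cocycle}, which also gives the two identities for $gh$. Uniqueness is clear.
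\end{proof}

\begin{prop}\label{P:transient}
For each $x\in X_*$, the Schreier graph of $N_d$ on $Y_x=E\times\{x\}\times E$ is connected and transient.
\end{prop}

\begin{proof}
The generators $a_{k,\sigma}$ preserve $Y_x$, and we omit $x$ from the notation. Identify finite words with elements of $E$ by padding with zeros. The graph contains the following edges:
\begin{itemize}
\item $(w,u)\sim(w,u')$, whenever $u\sim u'$ in some $\Lambda_{d,n}$;
\item $(w,u)\sim(w',u)$, whenever $\|u\|\le d-1$ and $w\sim w'$ in some $\Lambda_{0,n}$.
\end{itemize}
Indeed, $a_{\|u\|,\sigma}$ permutes the first digit of $w$, and $a_{\|u\|+1,\sigma}$ permutes the digit following the first non-zero digit of $w$. Connectivity now follows from Lemma~\ref{L:res0}.

For $k\ge k_0$, with $k_0$ large, let $\nu_k$ be the uniform measure on $X^k\times U_{m^k}$. We go from $\nu_k$ to $\nu_{k+1}$ in two moves.

First, for each $u\in U_{m^k}$, move $w$ from the uniform measure on $X^k$ to the uniform measure on $X^{k+1}$, inside a copy of $\Lambda_{0,k+1}$. These copies are disjoint. By Lemma~\ref{L:res0} and \eqref{E:theta}, the energy is at most
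\[
Cm^{\theta k}/|U_{m^k}|\le Cm^{(\theta-d+1)k}\le Cm^{-k/2}.
\]
Second, for each $w\in X^{k+1}$, move $u$ from the uniform measure on $U_{m^k}$ to the uniform measure on $U_{m^{k+1}}$, inside a copy of $\Lambda_{d,m^{k+1}}$. These copies are disjoint as well. By Lemma~\ref{L:resd}, the energy is at most
\[
C\sqrt{m^{k+1}}\big/m^{k+1}\le Cm^{-k/2}.
\]

The $\ell^2$ norms of these flows are summable in $k$, and $\nu_k\to0$ pointwise. Their sum is therefore a flow of finite energy from the finitely supported measure $\nu_{k_0}$ to infinity. A connected graph carrying such a flow is transient \cite[Chapter 2]{LP16}.
\end{proof}

\subsection{A non-constant bounded harmonic function}

\begin{proof}[Proof of Theorem \ref{T:quadratic}]
Let $G=\langle\supp\mu\rangle$, and let $O\subset Y$ be the $G$-orbit of $o_1$. We check the hypotheses of Lemma~\ref{L:lamp} with $L=D_{d-1}$ and $L_0=D_{d-2}$.

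(i) Each generator of $N_d$ is a product of elements of $\supp\mu$. By the Cauchy--Schwarz inequality, the Dirichlet form of the Schreier graph of $N_d$ on $O$ is at most a constant (depending on $\mu$) times the Dirichlet form of the chain induced by $\mu$. The chain is therefore transient, by Proposition~\ref{P:transient} and Dirichlet's principle.

(ii) Let $|g|$ be the word length in $A_{-1}\cup\dots\cup A_d$. By Lemma~\ref{L:twoscale}, we have $c(g,y)\notin D_{d-2}$ for at most $(m-1)|g|$ points $y$. So (ii) follows from the finite first moment.

(iii) Let $y\in O\cap Y_x$. Take a shortest path from $y$ to $o_x$ in the Schreier graph of $N_d$, and let $h\in N_d$ be the product of the generators along it. Each of them is applied at a point of $Y_x$ other than $o_x$, so $c(h,y)\in D_{d-2}$. For $\sigma\ne e$, the element $a_{d,\sigma}$ fixes $o_x$, and $c(a_{d,\sigma},o_x)=a_{d-1,\sigma}$. Hence $a=ha_{d,\sigma}h^{-1}\in G$ fixes $y$, and
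\[
c(a,y)=c(h,y)\,a_{d-1,\sigma}\,c(h,y)^{-1}.
\]
The element $a_{d-1,\sigma}$ has at least $\binom n{d-1}$ non-trivial sections at level $n$, whereas each element of $D_{d-2}$ has $O(n^{d-2})$. So $a_{d-1,\sigma}\notin D_{d-2}$, and therefore $c(a,y)\notin D_{d-2}$.
\end{proof}

\section{Proof of Theorem \ref{T:bounded}}\label{S:bounded}

\subsection{Sections in groups of bounded type}

An automorphism $g$ is of \emph{bounded type} if there are finitely many rays and an integer $K$ such that, for every vertex $v$ off these rays, all sections of $g|_v$ at level $K$ are trivial. After increasing $K$, we may take these to be exactly the rays along which all sections of $g$ are non-trivial. They are called the \emph{singular rays} of $g$.

Let $S$ be a finite symmetric generating set of $G$, and let $K$ be valid for all its elements. Let $\Abb_\infty$ be the finite set of singular rays of elements of $S$, and $\Abb_n$ the set of their vertices at level $n$. Let $\W_n$ be the set of vertices of level $n$ at which some element of $S$ has a non-trivial section, and put $\Bbb_n=\W_n\setminus\Abb_n$. For large $n$, each $v\in\Abb_n$ lies on a unique ray of $\Abb_\infty$, which we write as $\gamma_vv$. We use the following description of the sections.

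\begin{prop}[{\cite[Section 4.1]{AAMV16}}]\label{P:AAMV}
The sets $\W_n$ have bounded size. For all large $n$ we have $v^{(n-K)}\in\Abb_{n-K}$ whenever $v\in\W_n$, and there is a set $S_n$, of size bounded independently of $n$, that contains every product $s_1|_{v_1}\cdots s_p|_{v_p}$ with $s_i\in S$ for which either
\begin{itemize}
\item all the $v_i$ lie in $\Bbb_n$, or
\item all the $v_i$ lie in $\Abb_n$, and $\gamma_{v_i}\cdot s_i|_{v_i}=\gamma_{v_{i+1}}$ for all $i<p$.
\end{itemize}
\end{prop}

\subsection{Vanishing of asymptotic entropy}

The scheme is that of \cite{AAMV16}, with Lemma~\ref{L:cross} in place of the ascension diagrams. The cut sets below are those used to prove recurrence in \cite{Bo07,JNS16}. Constants $C$ depend only on $S$ and the tree.

\begin{proof}[Proof of Theorem \ref{T:bounded}]
Let $\Omega_j$ be the finite set of rays that agree with some ray of $\Abb_\infty$ beyond level $j$, and let $\Omega=\bigcup_j\Omega_j$. A generator $s$ maps its singular rays to those of $s^{-1}$, and changes only finitely many digits of any other ray. Hence $\Omega$ is $G$-invariant. A ray of $\Omega_j$ that is moved out of $\Omega_j$ by $s$ must pass through $\W_j$. So there are at most $|\W_j||\Abb_\infty|\le C$ such rays.

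Fix $N\ge1$. Choose $j_1<\dots<j_N$ with $\Omega_{j_i}\cdot S\subset\Omega_{j_{i+1}}$, and define a function on $\Omega$ by
\[
f=\frac1N\sum_{i=1}^N\mathbf 1_{\Omega\setminus\Omega_{j_i}} .
\]
Then $f=0$ on $\Abb_\infty$ and $f=1$ outside $\Omega_{j_N}$. For $s\in S$, the differences $|f(\eta\cdot s)-f(\eta)|$ are at most $1/N$, and their sum over $\eta\in\Omega$ is at most $C$. For a lift of $\mu$, Lemma~\ref{L:cross} thus gives
\[
\E N_f(\bw_t)\le Ct\,\varepsilon_N,\qquad\text{where}\quad\varepsilon_N=\E\big[\,|\bu_1|\min\{1,|\bu_1|/N\}\big].
\]
By dominated convergence, $\varepsilon_N\to0$ as $N\to\infty$.

Choose $n$ so large that Proposition~\ref{P:AAMV} applies and no ray of the finite set $\Omega_{j_N}\setminus\Abb_\infty$ passes through $\W_n$. This is possible because a ray through $\W_n$ agrees with a singular ray up to level $n-K$.

Let $\bw=s_1\dots s_L$ represent $g$, and let $v$ be a vertex of level $n$. The section $g|_v$ is the product of the sections $s_i|_{v_{i-1}}$ over the times $i$ with $v_{i-1}\in\W_n$. Call two consecutive such times $i<i'$ \emph{linked} in either of the following cases:
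\begin{itemize}
\item $v_{i-1}$ and $v_{i'-1}$ both lie in $\Bbb_n$;
\item both lie in $\Abb_n$, and $s_i\cdots s_{i'-1}$ maps the singular ray through $v_{i-1}$ to the singular ray through $v_{i'-1}$.
\end{itemize}
The section of $s_i\cdots s_{i'-1}$ at $v_{i-1}$ is $s_i|_{v_{i-1}}$. So by Proposition~\ref{P:AAMV}, the product over a run of linked times belongs to $S_n$.

Suppose that $i$ and $i'$ are not linked. Then at least one of the vertices $v_{i-1}$, $v_{i'-1}$ lies in $\Abb_n$. Follow the singular ray through it, forwards or backwards along $\bw$, to the other of the times $i-1$, $i'-1$. We arrive at a ray of $\Omega\setminus\Abb_\infty$ passing through $\W_n$, where $f=1$. Thus $[i-1,i'-1]$ is a crossing of $f$ by a trajectory in $\Omega$ whose initial ray passes through $v$. For fixed $v$ these intervals have disjoint interiors.

It follows that the sections of $g$ at level $n$ are words in $S_n$ of total length at most $m_1\cdots m_n+N_f(\bw)$. The sets $S_n$ have bounded size, so
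\[
H(\mu^{*t})\le C_n+Ct\,\varepsilon_N ,
\]
where $C$ depends on neither $n$ nor $N$. Divide by $t$, and let first $t\to\infty$ and then $N\to\infty$. This gives $H(\mu^{*t})=o(t)$.
\end{proof}

\subsection{Sharpness of the moment condition}

The example below adapts Erschler's construction \cite{Er04}.

\begin{prop}\label{P:sharp}
For every $m\ge3$ and $0<p<1$, the group $M_{0,m}$ carries a symmetric generating measure with finite moment of order $p$ that does not have the Liouville property.
\end{prop}

\begin{proof}
Let $\sigma=(0\,1)$ and $\tau=a_{-1,\sigma}a_{0,\sigma}$. Fix $p<p'<1$, and let $J$ be a random non-zero integer with $\P(J=j)$ proportional to $|j|^{-1-p'}$. Let $\mu$ be the average of the law of $\tau^J$ and the uniform measure on $A_{-1}\cup A_0$. This measure has a finite moment of order $p$.

We apply Lemma~\ref{L:lamp} to the action on $E$, which is transitive by Lemma~\ref{L:res0}. Let $c(g,\xi)\in A_0$ be the eventual value of $g|_{\xi^{(j)}}$, and take $L=A_0$ and $L_0=\{e,a_{0,\sigma}\}$.

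By Lemma~\ref{L:res0} for the binary alphabet, the orbit of $\bar0$ under the dihedral group $\langle a_{-1,\sigma},a_{0,\sigma}\rangle$ is infinite. Hence so is its orbit under $\tau$. The random walk on $\mathbb Z$ with step $J$ is transient because $p'<1$, so (i) follows by Rayleigh monotonicity.

For $s\in A_{-1}\cup A_0$ we have $c(s,\xi)=e$ unless $s\in A_0$ and $\xi=\bar0$, in which case $c(s,\xi)=s$. In particular $c(\tau^j,\xi)\in L_0$ for all $j$ and $\xi$, and (ii) holds. For (iii), take $a=ha_{0,\sigma'}h^{-1}$, where $\sigma'\notin\{e,\sigma\}$ and $h$ is the product of the generators along a shortest path from $\xi$ to $\bar0$. Then $a$ fixes $\xi$, and $c(a,\xi)=a_{0,\sigma'}\notin L_0$.
\end{proof}

\end{document}
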